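# Convergence of the piecewise linear Dziuk and Barrett–Garcke–Nürnberg schemes for closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence of three classical methods for moving a triangulated closed surface in $\mathbb R^3$: Dziuk's scheme for mean curvature flow (1990), and the Barrett–Garcke–Nürnberg (BGN) schemes for mean curvature flow and surface diffusion (2008). The elements are piecewise linear and no stabilization is added. For the BGN schemes the surface energy may be any sum of ellipsoidal norms. We obtain an $O(h+\tau)$ error bound and show that the mesh does not degenerate, provided $h^2\ll\tau\ll1$ up to logarithmic factors.

## 1. The problem and the result

### 1.1 The schemes

Let
$$\gamma(p)=\sum_{i=1}^L\gamma_i(p),\qquad \gamma_i(p)=(p\cdot G_ip)^{1/2},$$
where the $G_i$ are symmetric positive definite $3\times3$ matrices. The isotropic case is $\gamma(p)=|p|$.

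Let $\Gamma(t)\subset\mathbb R^3$, $0\le t\le T$, be a smooth family of closed, connected, embedded surfaces. Near $\Gamma(t)$ let $s(\cdot,t)$ be the signed distance, positive outside, and put $\xi=Ds$ and $H=\operatorname{div}\gamma'(\xi)$. We assume that the outward normal velocity is
$$\mathcal V=-H\quad\text{(mean curvature flow)}\qquad\text{or}\qquad \mathcal V=\Delta_\Gamma H\quad\text{(surface diffusion)}.$$

Let $\Sigma^0$ be a shape-regular, quasi-uniform triangulated surface of mesh size $h\le1/3$. Its vertices lie on $\Gamma(0)$, and the nearest-point projection $\Sigma^0\to\Gamma(0)$ is a homeomorphism. Let $V_h$ be the continuous piecewise linear functions and $I_h$ the nodal interpolation.

Put $t_m=m\tau$. The schemes compute $X^m\in V_h^3$ with $X^0=\mathrm{id}$, and $\Sigma^m=X^m(\Sigma^0)$. Functions on different $\Sigma^m$ are identified through the maps $X^m$.

On $\Sigma^m$ we use the following notation.

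- $\nu$ is the outer unit normal and $P=I-\nu\nu^T$.
- $\nabla$ is the tangential gradient, taken row by row for vector fields.
- $(\cdot,\cdot)$ is the $L^2$ product and $(f,f')^h=\int I_h(ff')$.
- $\omega(z)=\sum_{K\ni z}|K|\nu_K/\sum_{K\ni z}|K|$ is the averaged normal at a vertex $z$.

Let $\tilde G_i=(\det G_i)^{1/2}G_i^{-1}$, and let $\mathbf t^i_1,\mathbf t^i_2$ be a positively oriented $\tilde G_i$-orthonormal basis of $\nu^\perp$. Define
$$Q_\nu(F,F')=\sum_{i=1}^L\gamma_i(\nu)\sum_{j=1}^2F\mathbf t^i_j\cdot\tilde G_iF'\mathbf t^i_j,\qquad a(v,\eta)=\int_{\Sigma^m}Q_\nu(\nabla v,\nabla\eta).$$
In the isotropic case $a(v,\eta)=(\nabla v,\nabla\eta)$.

**The BGN schemes** [2, 3]. Find $(X^{m+1},\kappa^{m+1})\in V_h^3\times V_h$ such that, for all $(\eta,\chi)\in V_h^3\times V_h$,
$$a(X^{m+1},\eta)=(\kappa^{m+1},\omega\cdot\eta)^h,\qquad \big((X^{m+1}-X^m)\cdot\omega,\chi\big)^h=-\tau\,\mathfrak m(\kappa^{m+1},\chi).$$
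For mean curvature flow, **(MC)**, take $\mathfrak m(\kappa,\chi)=(\kappa,\chi)^h$. For surface diffusion, **(SD)**, take $\mathfrak m(\kappa,\chi)=(\nabla\kappa,\nabla\chi)$.

**Dziuk's scheme (Dz)** [4], for isotropic mean curvature flow. Find $X^{m+1}\in V_h^3$ such that
$$(X^{m+1}-X^m,\eta)+\tau\,a(X^{m+1},\eta)=0\qquad\forall\eta\in V_h^3.$$

### 1.2 Main theorem

We first define the velocity $B$ that the vertices follow in the limit. For (Dz), $B=-H\xi$ on $\Gamma(t)$. For (MC) and (SD), $B$ minimizes $\int_{\Gamma(t)}Q_\xi(\nabla_\Gamma B,\nabla_\Gamma B)$ subject to $B\cdot\xi=\mathcal V$. In the isotropic case this is the velocity of Hu and Li [10].

No nonzero constant field is tangent to $\Gamma(t)$, so this functional is $H^1$-coercive on tangent fields. Hence $B$ exists and is unique, and it is smooth in space and time by elliptic regularity. Let $\Phi_t:\Gamma(0)\to\Gamma(t)$ be its flow and put $Z^m=I_h\Phi_{t_m}$. Set
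$$\ell=|\log h|,\qquad \epsilon=h+\tau,\qquad \rho=\frac{\epsilon}{\sqrt\tau}=\frac h{\sqrt\tau}+\sqrt\tau .$$

**Theorem.** Consider (MC), (SD) or (Dz). There are constants $c_0,C>0$, depending only on $\gamma$, the exact solution and the regularity constants of the initial mesh, such that the following holds for $t_m\le T$ whenever
$$\ell^9\rho\le c_0.\tag{1}$$

1. Every step is uniquely solvable. The surfaces $\Sigma^m$ are embedded, their meshes are uniformly shape-regular and quasi-uniform, and
$$\|X^m-Z^m\|_{W^{1,\infty}(\Sigma^0)}\le C\ell^{9/2}\rho.$$
2. Position and normal converge:
$$\|s(\cdot,t_m)\|_{L^2(\Sigma^m)}+\|\nu-\xi(\cdot,t_m)\|_{L^2(\Sigma^m)}\le C(h+\tau).$$
The Hausdorff distance between $\Sigma^m$ and $\Gamma(t_m)$ is at most $C\ell^{1/2}(h+\tau)$.
3. The curvature converges:
$$\sum_{t_{m+1}\le T}\tau\,\|\kappa^{m+1}-H(\cdot,t_m)\|^2\le C(h+\tau)^2.$$
The norm is that of $L^2(\Sigma^m)$ for (MC) and $H^1(\Sigma^m)$ for (SD). For (Dz) the same bound holds for $(X^{m+1}-X^m)/\tau+H\xi$ in $L^2(\Sigma^m)$.

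Condition (1) amounts to $C_1h^2\ell^{18}\le\tau\le C_1^{-1}\ell^{-18}$ with $C_1$ large. For small $h$ it allows $\tau\simeq h^\alpha$ for every $0<\alpha<2$. The order $h$ for the normal is optimal, because $\nu$ is piecewise constant.

The theorem does not cover $\tau=O(h^2)$ or the spatially semidiscrete schemes. We do not claim that the logarithms or the rate for the distance are sharp.

### 1.3 Previous results

- **Dziuk's scheme on closed surfaces.** B. Li [5] proved convergence of the semidiscrete scheme for elements of degree $k\ge6$. Bai and B. Li [6] treated the fully discrete scheme for $k\ge3$.
- **BGN for curves.** Convergence of the unstabilized scheme for curve shortening flow was proved in 2026 by Y. Li [7] and, under the condition $h\le c\tau^2$, by Rao [8].
- **BGN on closed surfaces.** Y. Li [9] proved $O(h^2)$ convergence of an isoparametric version for isotropic mean curvature flow, with $k\ge6$ and $\tau\simeq h^2$.
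- **Other methods.** Kovács, B. Li and Lubich [11] analysed different methods, which also evolve the normal and the curvature, for $k\ge2$. B. Li and Tang [12] reached $k=1$ for the semidiscrete method of that type for mean curvature flow.

To our knowledge, the theorem is the first convergence result on general closed surfaces for the Dziuk and BGN schemes as originally proposed, with $k=1$. For the BGN schemes with surface diffusion or anisotropy, we know of no earlier convergence result on closed surfaces for any degree.

### 1.4 The idea

In [1, Lemma 2.3 and Corollary 2.4], Barrett, Garcke and Nürnberg stabilize an anisotropic phase field scheme by freezing the coefficient of each ellipsoidal norm separately. The resulting linear operator dominates the increment of the energy. The parametric counterpart of this construction is the form $a$ of [3].

We use this domination to estimate errors. Its second-order form, inequality (2) below, has two consequences.

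- The numerical dissipation controls a relative energy, with a surplus that bounds the error in each displacement (Lemma 5).
- The stiff part of the error propagator decays geometrically, even in $W^{1,\infty}$ (Lemma 8(b)).

The tangential residual is quadratic in the error of the normal. These two facts therefore bound the accumulated mesh distortion. No inverse estimate from $H^1$ to $W^{1,\infty}$ is needed, and this is what permits $k=1$.

Lemma 2 is a calibration identity in the spirit of Fischer, Hensel, Laux and Simon [13]. Measuring the error by the distance follows [6]. Lemma 6 adapts Dolzmann's discrete Campanato method [14]. The subtraction of an elliptically induced tangential error in Section 6 has an analogue for curves in [8].

## 2. The quadratic majorant

Consider matrices $F$ with $F\nu=0$. Write $Q_\nu(F)=Q_\nu(F,F)$ and $n(F)=(\operatorname{tr}F)\nu-F^T\nu$.

The form $Q_\nu$ depends smoothly on $\nu$, and $Q_\nu(F)\simeq|F|^2$. The Hessian $\gamma''(\nu)$ annihilates $\nu$ and is uniformly positive definite on $\nu^\perp$.

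**Lemma 1.** We have $Q_\nu(P,F)=\gamma'(\nu)\cdot n(F)$ and
$$\gamma''(\nu)p\cdot p\le Q_\nu(F),\qquad p=F^T\nu.\tag{2}$$

*Proof.* Both statements are additive in $i$, so we may assume $L=1$. Let $\mathbf e_1,\mathbf e_2$ be a positively oriented orthonormal basis of $\nu^\perp$.

By the definition of $\tilde G$, the $\tilde G$-area of the parallelogram spanned by $v,w$ is $\gamma(v\times w)$. In particular $\mathbf t_1\times\mathbf t_2=\nu/\gamma(\nu)$. The area of a parallelogram is at most half the sum of the squares of two adjacent sides. Therefore
$$\gamma(F\mathbf e_1\times F\mathbf e_2)=\gamma(\nu)\,\gamma(F\mathbf t_1\times F\mathbf t_2)\le\tfrac12Q_\nu(F),$$
with equality at $F=P$. Replacing $F$ by $P+rF$ gives
$$\gamma\big(\nu+r\,n(F)+r^2F\mathbf e_1\times F\mathbf e_2\big)\le\tfrac12Q_\nu(P+rF),$$
with equality at $r=0$. Comparing first derivatives proves the first claim.

The vector $n_0=G\nu/\gamma(\nu)^2$ satisfies $n_0\cdot\nu=1$ and is $\tilde G$-orthogonal to $\nu^\perp$. For the rank-one matrix $n_0p^T$ the $r^2$ term on the left vanishes. Comparing second derivatives thus gives $\gamma''(\nu)p\cdot p\le Q_\nu(n_0p^T)$.

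Finally, $F-n_0p^T$ has range in $\nu^\perp$. Hence $Q_\nu(F)=Q_\nu(F-n_0p^T)+Q_\nu(n_0p^T)$, and (2) follows. ∎

## 3. The error equation

### 3.1 Conventions

Put $\Lambda=\ell^{3/2}$, so that (1) reads $\Lambda^6\rho\le c_0$. The constants $c,C$ and those in $\lesssim$ and $O(\cdot)$ are independent of $h$, $\tau$, $c_0$ and the time level. We write $o(1)$ for quantities that become uniformly small as $c_0\to0$. Examples are $h$, $\tau$ and $h/\sqrt\tau$.

Extend $B$, and other fields given only on $\Gamma(t)$, constantly along normals. Then $\partial_ts+\xi\cdot B=0$ near $\Gamma(t)$. All ambient fields are cut off smoothly outside a fixed tubular neighbourhood.

Call level $m$ **admissible** if $X^m$ is defined and
$$\|X^m-Z^m\|_{W^{1,\infty}(\Sigma^0)}\le\rho^{1/2}.$$
Then $\Sigma^m=(\mathrm{id}+\psi)(\Gamma(t_m))$ with $\|\psi\|_{W^{1,\infty}}\lesssim\rho^{1/2}$. Consequently:

- $\Sigma^m$ is embedded and uniformly bi-Lipschitz to $\Sigma^0$, so its mesh is shape-regular and quasi-uniform;
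- $|s|+|\nu-\xi|\lesssim\rho^{1/2}$ on $\Sigma^m$;
- near each $x_0\in\Sigma^m$, the surface is a graph over a disc of fixed radius $R_0$, centred at $x_0$, in the plane orthogonal to $\xi(x_0)$.

Until Section 6 we fix an admissible level, drop its index, and evaluate ambient fields at $t_m$.

Let $\|\cdot\|_p$ and $\|\cdot\|_{1,p}$ be the $L^p(\Sigma)$ and $W^{1,p}(\Sigma)$ norms, with $\|\cdot\|=\|\cdot\|_2$. For a functional on $V_h^3$ put $\|f\|_*=\sup_\eta|f(\eta)|/\|\eta\|_{1,1}$. Let $[v]$ be the piecewise constant function equal to $\|v\|_{W^{1,\infty}(K)}$ on each triangle $K$.

Since $\Sigma$ is two-dimensional, finite element functions satisfy the standard estimates
$$\|v\|\lesssim\|v\|_{1,1},\quad \|v\|_\infty\lesssim\ell^{1/2}\|v\|_{1,2},\quad \|[v]\|_p\lesssim\|v\|_{1,p},\quad (v,v)^h\simeq\|v\|^2.\tag{3}$$
If a multiplier $M$ has Lipschitz constant $L_K$ on $K$, then on $K$
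$$h^{-1}|I_h(Mv)-Mv|+|\nabla I_h(Mv)-M\nabla v|\lesssim L_K\max_K|v|.\tag{4}$$
To see this at a point $x$, bound the nodal values of $(M-M(x))v$.

Define the nodal normal component, normal extension and tangential projection by
$$N\eta=I_h(\xi\cdot\eta),\qquad E\chi=I_h(\chi\xi),\qquad \Pi=I-EN.$$
These operators are bounded in $L^p$ and $W^{1,p}$, and $NE=I$, $N\Pi=0$. The normals of $\Gamma$ span $\mathbb R^3$, so $|v|\lesssim\|Nv\|$ for constant $v$. Poincaré's inequality then gives
$$\|v\|\lesssim\|\nabla v\|+\|Nv\|\qquad(v\in V_h^3).\tag{5}$$

The geometric errors are
$$u=s|_\Sigma,\qquad d=I_hu,\qquad g=\epsilon+[u],\qquad e=\|g\|,\qquad \Theta=\|g\|_\infty.$$
Admissibility gives $\Theta\lesssim\rho^{1/2}\le\ell^{-1}$. We also have $[u-d]\lesssim h$, $\|I_h(\omega-\xi)\|\lesssim e$ and $\|I_h(\omega-\xi)\|_\infty\lesssim\Theta$.

From $\nabla u=P\xi$, $D^2s\,\xi=0$ and the interpolation estimate on each triangle,
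$$\xi-\nu=\nabla u+O(g^2),\qquad \nabla N\eta=(\nabla\eta)^T\nu+D^2s\,\eta+O(g[\eta]).\tag{6}$$
For smooth $f$, the vertex quadrature rule on each triangle gives
$$(f,\omega\cdot\eta)^h=\int f\,\nu\cdot\eta+O\Big(h^2\int[\eta]\Big).\tag{7}$$

**Solvability.** The step from an admissible level is uniquely solvable. This is clear for (Dz). For BGN, a solution $(v,\kappa)$ of the homogeneous system satisfies $a(v,v)+\tau\mathfrak m(\kappa,\kappa)=0$. So $v$ is constant and $v\cdot\omega=0$ at all vertices. Then $\|Nv\|\lesssim\Theta|v|$, and (5) forces $v=0$. The first equation now gives $\kappa\omega=0$ at all vertices, so $\kappa=0$.

### 3.2 Consistency

Put $b(\chi,\chi')=\int\gamma''(\nu)\nabla\chi\cdot\nabla\chi'$.

**Lemma 2.** For $\eta\in V_h^3$,
$$a(\mathrm{id},\eta)=\int H\,\nu\cdot\eta+b(u,N\eta)+O\Big(\int g^2[\eta]\Big).\tag{8}$$
For a smooth tangent field $W$ on $\Gamma$ and a Lipschitz function $\chi$ on $\Sigma$,
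$$\int W\cdot\nabla\chi+(\operatorname{div}_\Gamma W)\chi=O\Big(\int g\,(|\chi|+|\nabla\chi|)\Big).\tag{9}$$

*Proof.* By Stokes' theorem on each triangle, $\int_\Sigma\nu\cdot\operatorname{curl}w=0$ for every Lipschitz field $w$ on $\Sigma$. Only tangential derivatives enter, and the edge terms cancel.

Taking $w=\gamma'(\xi)\times\eta$ gives
$$\int\gamma'(\xi)\cdot n(\nabla\eta)=\int H\,\nu\cdot\eta-\gamma''(\xi)\nu\cdot D^2s\,\eta.$$
By Lemma 1, therefore,
$$a(\mathrm{id},\eta)-\int H\,\nu\cdot\eta=\int\big(\gamma'(\nu)-\gamma'(\xi)\big)\cdot n(\nabla\eta)-\gamma''(\xi)\nu\cdot D^2s\,\eta.$$
By (6), both $\gamma'(\nu)-\gamma'(\xi)$ and $\gamma''(\xi)\nu=\gamma''(\xi)(\nu-\xi)$ equal $-\gamma''(\nu)\nabla u+O(g^2)$. Since $\gamma''(\nu)\nu=0$, the integrand on the right is
$$\gamma''(\nu)\nabla u\cdot\big((\nabla\eta)^T\nu+D^2s\,\eta\big)+O(g^2[\eta]).$$
The second formula in (6) gives (8).

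For (9), take $w=\chi\,\xi\times W$. Then
$$\int\nabla\chi\cdot\big((\xi\times W)\times\nu\big)+\chi\,\nu\cdot\operatorname{curl}(\xi\times W)=0.$$
On $\Gamma$ we have $(\xi\times W)\times\xi=W$ and $\xi\cdot\operatorname{curl}(\xi\times W)=\operatorname{div}_\Gamma W$. Now use $|u|+|\nu-\xi|\lesssim g$. ∎

On $\Gamma$ write $Q_\xi(\nabla_\Gamma B,\nabla_\Gamma\eta)=\sum_jW_j\cdot\nabla_\Gamma\eta_j$ with smooth tangent fields $W_j$, and put $B^\sharp=-(\operatorname{div}_\Gamma W_j)_{j=1}^3$. On $\Sigma$ we have $\nabla I_hB=\nabla_\Gamma B+O(g)$. Hence (9) yields
$$a(I_hB,\eta)=(B^\sharp,\eta)+O\Big(\int g[\eta]\Big).\tag{10}$$
For the BGN schemes, the Euler–Lagrange equation of $B$ says that $B^\sharp=\mu\xi$ for a smooth scalar $\mu$.

Define the displacement error, and for BGN the curvature error, by
$$y=X^{m+1}-X^m-\tau I_hB,\qquad \sigma=\kappa^{m+1}-I_h(H+\tau\mu).$$
Put $S=\|\sigma\|$ for (MC), $S=\|\sigma\|_{1,2}$ for (SD), and $S=\|y\|/\tau$ for (Dz). Finally put
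$$Y=\|y\|_{1,\infty},\qquad \mathcal D=\|y\|_{1,2}^2+\tau S^2.$$

Inserting (7), (8) and (10) into the schemes, and using $h,\tau\le g$, we obtain the **error equation**
$$a(y,\eta)+b(u,N\eta)=\mathcal F(\eta)+O\Big(\int g^2[\eta]\Big)\qquad\forall\eta\in V_h^3.\tag{11}$$
Here
$$\mathcal F(\eta)=\begin{cases}(\sigma,\omega\cdot\eta)^h&\text{for (MC), (SD)},\\ -\tau^{-1}(y,\eta)-(I_hB+H\nu+\tau B^\sharp,\eta)&\text{for (Dz)}.\end{cases}$$
For (Dz), $|I_hB+H\nu+\tau B^\sharp|\lesssim g$.

**Lemma 3.** For all three schemes, and all $\eta\in V_h^3$ and $\chi\in V_h$,
$$|\mathcal F(\eta)|\lesssim(S+e)\|\eta\|,\tag{12}$$
$$\mathcal F(y)\le-c\tau S^2+C\tau\big(e^2+\|y\|_{1,2}^2\big),\tag{13}$$
$$|(Ny,\chi)^h|\lesssim\tau(S+e)\|\chi\|_{1,2}+\Theta\|y\|\,\|\chi\|.\tag{14}$$

*Proof.* Estimate (12), and all three estimates for (Dz), are immediate from the definitions. For BGN the second equation of the scheme reads
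$$(y\cdot\omega,\chi)^h+\tau\mathfrak m(\sigma,\chi)=-\tau\Big\{(B\cdot\omega,\chi)^h+\mathfrak m\big(I_h(H+\tau\mu),\chi\big)\Big\}.$$
For (MC) the braces are $O(e\|\chi\|)$, because $B\cdot\xi+H=O(|u|)$. For (SD) they are $O(e\|\chi\|_{1,2})$, by (7) and by (9) with $W=\nabla_\Gamma H$. Replacing $\omega$ by $\xi$ on the left gives (14).

Taking $\chi=\sigma$ gives (13) for (MC). For (SD) it gives
$$\mathcal F(y)\le-\tau\|\nabla\sigma\|^2+C\tau eS.$$
To control the mean of $\sigma$, test (11) with $\eta=I_h\xi$. This gives $|(\sigma,\omega\cdot\xi)^h|\lesssim\|y\|_{1,2}+e$. Since $\omega\cdot\xi=1+o(1)$, Poincaré's inequality yields $S\lesssim\|\nabla\sigma\|+\|y\|_{1,2}+e$. Now (13) follows from Young's inequality. ∎

## 4. The relative energy inequality

**Lemma 4.** We have $\|Ny\|^2\le o(1)(\mathcal D+\tau e^2)$ and
$$a(y,y)-\tfrac12b(Ny,Ny)-\mathcal F(y)\ge c\mathcal D-C\tau e^2.\tag{15}$$
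Moreover, $\mathcal D\lesssim e^2$.

*Proof.* Taking $\chi=Ny$ in (14) gives $\|Ny\|^2\lesssim(\sqrt\tau+\Theta)(\mathcal D+\tau e^2)$.

Apply (2) to $F=\nabla y$ and use (6). After dropping a nonnegative term,
$$a(y,y)\ge b(Ny,Ny)-2\int\nabla Ny\cdot\gamma''(\xi)D^2s\,y-C\Theta\|y\|_{1,2}^2.$$
The columns of $\gamma''(\xi)D^2s$ are tangent on $\Gamma$. Apply (9) to the $j$-th column with $\chi=y_j\,Ny$, and sum over $j$. This shows that the integral is $O(\|Ny\|\,\|y\|_{1,2}+\Theta\|y\|_{1,2}^2)$. Hence
$$b(Ny,Ny)\le a(y,y)+o(1)(\mathcal D+\tau e^2).$$
By (5), $\|y\|_{1,2}^2\lesssim a(y,y)+\|Ny\|^2$. Together with (13), these bounds give (15).

Finally, (11) gives $a(y,y)-\mathcal F(y)\lesssim e\|y\|_{1,2}$. So (15) implies $\mathcal D\lesssim e^2$. ∎

Define the relative energy
$$\mathcal E=\tfrac12b(u,u)+\tfrac12(u,u)^h+\epsilon^2.$$
By (3) and $[u-d]\lesssim h$, we have $\mathcal E\simeq e^2$. A superscript $+$ denotes level $m+1$.

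**Lemma 5.** If levels $m$ and $m+1$ are admissible, then
$$u^+=u+Ny+\zeta,\qquad[\zeta]\lesssim(\tau+[y])(\epsilon+[y]),\tag{16}$$
$$\mathcal E^++c\mathcal D\le(1+C\tau+C\Theta^2)\,\mathcal E.\tag{17}$$

*Proof.* Admissibility of both levels gives $Y=o(1)$. Put $v=\tau I_hB+y$, so that $u^+(x)=s(x+v(x),t_m+\tau)$.

By Taylor's formula, $u^+-u$ equals $\tau\partial_ts+\xi\cdot v$ up to a remainder. On each triangle, this remainder and its gradient are $O((\tau+[y])^2)$. The function $\tau\partial_ts+\xi\cdot v$ has nodal interpolant $Ny$, because $\partial_ts+\xi\cdot B=0$. Its second derivatives on each triangle are $O(\tau+[y])$. This proves (16). In particular $[u^+]\lesssim g+[y]$.

Passing from $\Sigma^+$ to $\Sigma$ changes the coefficients of $b$ and $(\cdot,\cdot)^h$ by $O(\tau+[y])$ on each triangle. Making this change, and dropping $\zeta$, alters $\mathcal E^+$ by at most
$$C\int(\tau+[y])(g+[y])^2\le C\tau e^2+C\Theta e\|y\|_{1,2}+o(1)\mathcal D.$$
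Write $\mathcal R$ for any quantity with a bound of this last form. Then
$$\mathcal E^+-\mathcal E\le b(u,Ny)+\tfrac12b(Ny,Ny)+(d,Ny)^h+\tfrac12(Ny,Ny)^h+\mathcal R.$$
By (14) and Lemma 4, the two lumped terms are at most $C\tau Se+\mathcal R$. By (11), $b(u,Ny)=\mathcal F(y)-a(y,y)+\mathcal R$. Thus (15) gives
$$\mathcal E^+-\mathcal E\le-c\mathcal D+C\tau Se+\mathcal R.$$
Young's inequality proves (17). ∎

There is no factor $\tau$ in front of $\Theta^2$ in (17). We must therefore bound the unweighted sum $\sum_m\Theta_m^2$.

## 5. Maximum-norm estimates

In this section functions may be complex-valued, and forms are extended sesquilinearly. Call a family $A_\nu$ of sesquilinear forms on $3\times3$ matrices **elliptic** if it is bounded and Lipschitz in $\nu$, and $\operatorname{Re}A_\nu(F,F)\ge c|F|^2$ whenever $F\nu=0$.

Given $x_0\in\Sigma$, let $\Sigma_R$ be the part of the local graph at $x_0$ above the disc $D_R$ of radius $R$.

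**Lemma 6.** Let $A_\nu$ be elliptic, $h\le R\le R_0$, $G\ge0$ and $v\in V_h^3$. Suppose that
$$\Big|\int A_\nu(\nabla v,\nabla\eta)\Big|\le\int\big(G+C\Theta|\nabla v|\big)|\nabla\eta|$$
for all $\eta\in V_h^3$ supported in $\Sigma_R$. Then on every triangle containing $x_0$,
$$|\nabla v|\lesssim\ell G+R^{-1}\|\nabla v\|_{L^2(\Sigma_R)}.$$

*Proof.* Project orthogonally onto the plane of $D_R$, with origin $x_0$. The projection is affine, so $V_h$ becomes the piecewise linear space of a shape-regular, quasi-uniform planar mesh. Put $A=A_{\xi(x_0)}$. Since $\nu=\xi(x_0)+O(|x|+\Theta)$, in the plane we have
$$\Big|\int A(\nabla v,\nabla\eta)\Big|\lesssim\int\big(G+(|x|+\ell^{-1})|\nabla v|\big)|\nabla\eta|.\tag{18}$$
Let $c_r$ be the mean of $\nabla v$ on $D_r$, and let $\operatorname{ex}(r)$ be the root mean square of $\nabla v-c_r$ on $D_r$.

*Claim.* There are $0<h_*\le\vartheta\le\frac12$ and $C$ with the following property. If $h\le h_*r$ and $|\int A(\nabla v,\nabla\eta)|\le G'r\|\nabla\eta\|$ for all discrete $\eta$ supported in $D_r$, then
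$$\operatorname{ex}(\vartheta r)\le\tfrac12\operatorname{ex}(r)+CG'.$$

Weak solutions of the homogeneous constant-coefficient system satisfy $\operatorname{ex}(\vartheta r)\le C_2\vartheta\operatorname{ex}(r)$, by interior regularity. Fix $\vartheta$ with $C_2\vartheta\le\frac14$.

Suppose the claim fails. Rescale to $r=1$, subtract affine functions, and normalize. Subtracting an affine function changes neither the hypothesis nor $\operatorname{ex}$. Since $\operatorname{ex}(\vartheta)\le\vartheta^{-1}\operatorname{ex}(1)$, we obtain discrete functions $v_j$, bounded in $H^1(D_1)$, with
$$h_j\to0,\qquad G_j'\to0,\qquad \operatorname{ex}_j(1)=1,\qquad\operatorname{ex}_j(\vartheta)>\tfrac12.$$
Along a subsequence the coefficients converge to some $A$, and $v_j\to v_\infty$ weakly in $H^1$ and strongly in $L^2$. Testing with interpolants of smooth functions shows that $v_\infty$ solves the homogeneous system.

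Take $0\le\psi\in C_c^\infty(D_1)$ with $\psi=1$ on $D_{1/2}$. Interpolation on each triangle gives $\|\nabla(\psi v_j-I_h(\psi v_j))\|\lesssim h_j$. Hence
$$\int A\big(\nabla v_j,\nabla(\psi v_j)\big)\to0=\int A\big(\nabla v_\infty,\nabla(\psi v_\infty)\big).$$
It follows that $\int\psi A(\nabla(v_j-v_\infty),\nabla(v_j-v_\infty))\to0$, so the gradients converge strongly on $D_{1/2}$. Then $\operatorname{ex}_\infty(\vartheta)\ge\frac12$ while $\operatorname{ex}_\infty(1)\le1$. This contradicts the choice of $\vartheta$ and proves the claim.

By (18), the claim applies with $G'\lesssim G+(r+\ell^{-1})(|c_r|+\operatorname{ex}(r))$. Also $|c_{\vartheta r}|\le|c_r|+\vartheta^{-1}\operatorname{ex}(r)$. Put $r_j=\vartheta^jR$ and $M_j=|c_{r_j}|+2\vartheta^{-1}\operatorname{ex}(r_j)$. As long as $r_j\ge h/h_*$,
$$M_{j+1}\le\big(1+Cr_j+C\ell^{-1}\big)M_j+CG.$$
The iteration stops after $J\lesssim\ell$ steps, at a radius $r_J\simeq h$. Hence $M_J\lesssim M_0+\ell G$. Each triangle containing $x_0$ covers a fixed fraction of $D_{r_J}$, and $\nabla v$ is constant on it. ∎

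Say that a form $\mathcal A$ on $V_h^3$ has **principal part** $A_\nu$ if
$$\Big|\mathcal A(v,\eta)-\int A_\nu(\nabla v,\nabla\eta)\Big|\lesssim\Theta\int|\nabla v||\nabla\eta|+\|v\|_\infty\|\eta\|_{1,1}+\|v\|_{1,2}\|\eta\|.$$
By (4), when computing principal parts we may let $N$, $EN$ and $\Pi$ act on a gradient $F$ as $F^T\nu$, $\nu\nu^TF$ and $PF$. Lemma 6 with $R=R_0$, together with (3), gives the following.

**Corollary 7.** If $\mathcal A$ has an elliptic principal part, then
$$\|v\|_{1,\infty}\lesssim\Lambda\big(\|\mathcal A(v,\cdot)\|_*+\|v\|_{1,2}\big).$$
If $\mathcal A$ is also $H^1$-coercive, the last term can be omitted.

Put $\tilde b=b+(\cdot,\cdot)$ and $\tilde a=a+C_3(\cdot,\cdot)$. By (2) and (6), we can fix $C_3\ge1$ so that
$$\tilde b(N\eta,N\eta)\le\tfrac32\,\tilde a(\eta,\eta)\qquad\forall\eta\in V_h^3.\tag{19}$$
For $\chi\in V_h$ define $z_\chi\in V_h^3$ and $U\chi\in V_h$ by
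$$\tilde a(z_\chi,\eta)+\tilde b(\chi,N\eta)=0\quad\forall\eta\in V_h^3,\qquad U\chi=\chi+Nz_\chi.$$
In view of (11) and (16), $U$ is the leading part of the map $d\mapsto d^+$.

**Lemma 8.**

(a) For $v\in V_h^3$,
$$\|v\|_{1,\infty}\lesssim\Lambda\|\tilde a(v,\cdot)\|_*,\qquad \|v\|_{1,\infty}\lesssim\Lambda\big(\|Nv\|_{1,\infty}+\|\tilde a(v,\Pi\,\cdot)\|_*\big).$$

(b) There is a fixed $q<1$ such that $\|U^j\chi\|_{1,\infty}\lesssim\Lambda q^j\|\chi\|_{1,\infty}$ for all $j\ge0$ and $\chi\in V_h$.

(c) Suppose that $v\in V_h^3$ is real and, for all $\eta\in V_h^3$,
$$|(\nabla v,\nabla\eta)+\tau^{-1}(v,\eta)|\le G\big(\|\nabla\eta\|_1+\tau^{-1/2}\|\eta\|_1\big).$$
Then $\|v\|_{1,\infty}\lesssim\ell G$.

*Proof.* (a) Apply Corollary 7 to $\tilde a$ and to $\tilde a(\Pi v,\Pi\eta)+\tilde b(Nv,N\eta)$. Both forms are $H^1$-coercive and have elliptic principal parts. For the second bound use $\Pi v=v-ENv$.

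(b) We have $\tilde b((I-U)\chi,\chi')=\tilde a(z_\chi,z_{\chi'})$, so $U$ is self-adjoint with respect to $\tilde b$. Moreover,
$$\tilde a(z_\chi,z_\chi)=\sup_\eta\frac{|\tilde b(\chi,N\eta)|^2}{\tilde a(\eta,\eta)}.$$
By (19) this is at most $\frac32\tilde b(\chi,\chi)$. Taking $\eta=E\chi$ shows that it is at least $c_1\tilde b(\chi,\chi)$ for a fixed $c_1\in(0,\frac12)$. So the spectrum of $U$ lies in $[-\frac12,1-c_1]$. For $1-c_1/2\le q<1$, the resolvent is therefore uniformly bounded in $H^1$ on the circle $|\lambda|=q$.

We now bound the resolvent in $W^{1,\infty}$. Let $(\lambda-U)\chi=f$. Put $J_\alpha=\Pi+\alpha EN$ and $v=\Pi z_\chi+E\chi$. Then $Nv=\chi$ and $z_\chi=J_{\lambda-1}v-Ef$. For a parameter $\delta>0$, test the equation for $z_\chi$ with $J_{\lambda-1+\delta}\eta$. This gives
$$\mathcal A(v,\eta):=\tilde a(J_{\lambda-1}v,J_{\lambda-1+\delta}\eta)+(\bar\lambda-1+\delta)\,\tilde b(Nv,N\eta)=\tilde a(Ef,J_{\lambda-1+\delta}\eta).$$
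With $p=F^T\nu$ and $F'=PF+(\lambda-1)\nu p^T$, the principal part of $\mathcal A$ satisfies
$$A_\nu(F,F)=Q_\nu(F',F'+\delta\nu p^T)+(\bar\lambda-1+\delta)\,\gamma''(\nu)p\cdot\bar p.$$

First let $|\lambda|=1$. Then $1-\operatorname{Re}\lambda=\frac12|\lambda-1|^2$ and $F'^T\nu=(\lambda-1)p$. Applying (2) to the real and imaginary parts of $F'$ gives
$$(1-\operatorname{Re}\lambda)\,\gamma''(\nu)p\cdot\bar p\le\tfrac12Q_\nu(F').$$
Consequently, for a fixed small $\delta$,
$$\operatorname{Re}A_\nu(F,F)\ge\tfrac12Q_\nu(F')-C\delta|F'||p|+c\delta|p|^2\gtrsim|F'|^2+|p|^2\ge|F|^2.$$
By continuity, $A_\nu$ remains uniformly elliptic on $|\lambda|=q$ for a fixed $q<1$ close to $1$.

Corollary 7 and the $H^1$ resolvent bound now give
$$\|\chi\|_{1,\infty}\lesssim\|v\|_{1,\infty}\lesssim\Lambda\big(\|f\|_{1,\infty}+\|\chi\|_{1,2}\big)\lesssim\Lambda\|f\|_{1,\infty}.$$
The assertion follows from $U^j=\frac1{2\pi i}\oint_{|\lambda|=q}\lambda^j(\lambda-U)^{-1}\,d\lambda$.

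(c) Fix $x_0\in\Sigma$ and put
$$\psi=\exp\big(-\alpha|x-x_0|/\sqrt\tau\big),\qquad \mathcal W^2=\int\psi\big(|\nabla v|^2+\tau^{-1}|v|^2\big).$$
Test with $\eta=I_h(\psi v)$. By (4) and $h\le\sqrt\tau$,
$$(1-C\alpha)\mathcal W^2\lesssim G\,\mathcal W\Big(\int\psi\Big)^{1/2}.$$
Fix $\alpha>0$ small. Then $\int\psi\lesssim\tau$, so $\mathcal W\lesssim G\sqrt\tau$. With $R=\sqrt\tau$ this gives
$$\|\nabla v\|_{L^2(\Sigma_R)}\lesssim RG,\qquad\|v\|_{L^2(\Sigma_R)}\lesssim\tau G.$$
For $\eta$ supported in $\Sigma_R$, the Sobolev and Poincaré inequalities give $\|\eta\|+R^{-1}\|\eta\|_1\lesssim\|\nabla\eta\|_1$. Hence $|(\nabla v,\nabla\eta)|\lesssim G\|\nabla\eta\|_1$ for such $\eta$.

Since $x_0$ is arbitrary, Lemma 6 gives $\|\nabla v\|_\infty\lesssim\ell G$. The local $L^2$ bound on $v$ then gives $\|v\|_\infty\lesssim\ell G$. ∎

## 6. Proof of the theorem

We restore the time indices. We prove the following statement by induction on $n$, for $t_n\le T$.

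**(H$_n$)** Levels $0,\dots,n$ are admissible, and $\displaystyle\sum_{m\le n}\Theta_m^2+\sum_{m<n}Y_m^2\le\rho$.

Statement (H$_0$) holds because $X^0=Z^0$, $d^0=0$ and $\Theta_0\lesssim\epsilon\le\rho$. Assume (H$_n$). Norms at all admissible levels are uniformly equivalent.

We will need to compare two levels $m<k\le n$. Put
$$\Delta_{m,k}=t_k-t_m+\|X^k-X^m\|_{1,\infty}\lesssim\sum_{j=m}^{k-1}(\tau+Y_j)\lesssim(k-m)\rho^{1/2}.\tag{20}$$
The forms $\tilde a_k-\tilde a_m$ and $\tilde b_k-\tilde b_m$ have norm $O(\Delta_{m,k})$ on $W^{1,\infty}\times W^{1,1}$. Indeed, their coefficients on $\Sigma^0$ are smooth functions of the uniformly nondegenerate gradient of $X$. By (4), the differences of $N$, $E$ and $\Pi$ between the two levels have norm $O(\Delta_{m,k})$ on $W^{1,1}$ and on $W^{1,\infty}$.

### Step 1. Energy

Since $\sum_{m\le n}(\tau+\Theta_m^2)\lesssim1$, Lemma 5 and Gronwall's inequality give
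$$\max_{m\le n}e_m^2+\sum_{m<n}\mathcal D_m\lesssim\epsilon^2.\tag{21}$$
Put $f_m=S_m+e_m+\|y^m\|_{1,2}$. Since $n\le T/\tau$ and $\epsilon^2/\tau=\rho^2$,
$$\sum_{m<n}f_m^2\lesssim\rho^2,\qquad\sum_{m<n}\|y^m\|_{1,2}\lesssim\rho.\tag{22}$$

### Step 2. The maximal errors are square summable

Use (11), (12), the bound $[u-d]\lesssim h\lesssim e$, and the embedding $\|\eta\|\lesssim\|\eta\|_{1,1}$. At every admissible level they give
$$\|\tilde a_m(y^m,\cdot)+\tilde b_m(d^m,N_m\cdot)\|_*\lesssim f_m+\Theta_m^2.\tag{23}$$
By Lemma 8(a),
$$Y_m\lesssim\Lambda(f_m+\Theta_m).\tag{24}$$

Put $\hat f_m=f_m+\rho^{1/2}(\Theta_m+Y_m)$. By (22) and (H$_n$), $\sum_{m<n}\hat f_m^2\lesssim\rho^2$.

Fix $k\le n$ and freeze all operators at level $k$. For $m<k$, estimates (16), (20) and (23) give
$$\|\tilde a_k(y^m,\cdot)+\tilde b_k(d^m,N_k\cdot)\|_*+\|d^{m+1}-d^m-N_ky^m\|_{1,\infty}\lesssim(k-m)\hat f_m.$$
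Applying Lemma 8(a) at level $k$ to $y^m-z_{d^m}$, we obtain
$$\|d^{m+1}-U_kd^m\|_{1,\infty}\lesssim\Lambda(k-m)\hat f_m.$$
Since $d^0=0$, we have $d^k=\sum_{m<k}U_k^{k-1-m}(d^{m+1}-U_kd^m)$. Lemma 8(b) therefore yields
$$\Theta_k\lesssim\epsilon+\|d^k\|_{1,\infty}\lesssim\epsilon+\Lambda^2\sum_{m<k}(k-m)q^{k-m}\hat f_m.$$
The kernel $jq^j$ is summable. Young's convolution inequality, followed by (24), gives
$$\sum_{k\le n}\Theta_k^2\lesssim\Lambda^4\rho^2,\qquad\sum_{m<n}Y_m^2\lesssim\Lambda^6\rho^2.\tag{25}$$

### Step 3. The mesh

We claim that
$$\Big\|\sum_{m<k}y^m\Big\|_{1,\infty}\lesssim\Lambda^3\rho\qquad(k\le n).\tag{26}$$
To prove this, we split $y^m$ into a telescoping part and a summable part.

*The BGN schemes.* Let $w^m\in V_h^3$ minimize $\tilde a_m(w,w)$ subject to $N_mw=d^m$. Then $\tilde a_m(w^m,\Pi_m\cdot)=0$ and $w^0=0$. By Lemma 8(a), $\|w^m\|_{1,\infty}\lesssim\Lambda\Theta_m$.

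Test (11) with $\Pi_m\eta$. The $b$ term vanishes, and $\mathcal F(\Pi_m\eta)=(\sigma,(\omega-\xi)\cdot\Pi_m\eta)^h$. Hence
$$\|\tilde a_m(y^m,\Pi_m\cdot)\|_*\lesssim\|y^m\|+S_m\Theta_m+\Theta_m^2.$$
Comparing levels $m$ and $m+1$ gives
$$\|\tilde a_m(w^{m+1},\Pi_m\cdot)\|_*+\|N_mw^{m+1}-d^{m+1}\|_{1,\infty}\lesssim\Lambda(\tau+Y_m)\Theta_{m+1}.$$
Put $v^m=y^m-(w^{m+1}-w^m)$. By (16),
$$N_mv^m=-I_h\zeta^m+d^{m+1}-N_mw^{m+1}.$$
The second bound of Lemma 8(a), with $\tau\le\epsilon\le\Theta_m$, now gives
$$\|v^m\|_{1,\infty}\lesssim\Lambda\|y^m\|+\Lambda^2\big(S_m^2+Y_m^2+\Theta_m^2+\Theta_{m+1}^2\big).$$
By (22) and (H$_n$), these norms sum to $O(\Lambda^2\rho)$. By (25), $\|w^k\|_{1,\infty}\lesssim\Lambda^3\rho$. Since $\sum_{m<k}y^m=w^k+\sum_{m<k}v^m$, (26) follows.

*Dziuk's scheme.* Here $a=(\nabla\cdot,\nabla\cdot)$. The matrix $I-\xi\xi^T$ is symmetric, so (3) and (4) give
$$|(\Pi y,\eta)-(y,\Pi\eta)|\lesssim h\|y\|\,\|\eta\|,\qquad|a(\Pi y,\eta)-a(y,\Pi\eta)|\lesssim\ell^{1/2}\|y\|_{1,2}\|\eta\|_{1,1}.$$
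Testing (11) with $\Pi_m\eta$ therefore shows that $\Pi_my^m$ satisfies the hypothesis of Lemma 8(c) with
$$G\lesssim hS_m+\ell^{1/2}\|y^m\|_{1,2}+\Theta_m^2+\sqrt\tau\,\Theta_m.$$
By (22), (25), (H$_n$) and the Cauchy–Schwarz inequality, these bounds sum to $O(\Lambda^2\rho)$. Hence $\sum_{m<n}\|\Pi_my^m\|_{1,\infty}\lesssim\Lambda^3\rho$.

For the normal part put $w^m=E_md^m$. By (16),
$$E_mN_my^m-(w^{m+1}-w^m)=(E_m-E_{m+1})d^{m+1}-E_mI_h\zeta^m.$$
The $W^{1,\infty}$ norm of the right side is $O(Y_m^2+\Theta_m^2+\Theta_{m+1}^2)$, which sums to $O(\rho)$. Also $w^0=0$ and $\|w^k\|_{1,\infty}\lesssim\Theta_k\lesssim\Lambda^2\rho$. This proves (26).

*From (26) to the vertices.* In $W^{1,\infty}(\Sigma^0)$ we have $Z^{m+1}-Z^m=\tau I_hB(Z^m,t_m)+O(\tau^2)$. Thus
$$X^k-Z^k=\sum_{m<k}y^m+\tau\sum_{m<k}I_h\big(B(X^m,t_m)-B(Z^m,t_m)\big)+O(\tau).$$
The $m$-th term of the second sum has $W^{1,\infty}$ norm $O(\|X^m-Z^m\|_{1,\infty})$. Gronwall's inequality gives
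$$\max_{k\le n}\|X^k-Z^k\|_{1,\infty}\lesssim\Lambda^3\rho.\tag{27}$$

### Step 4. Continuation

Suppose $t_{n+1}\le T$. Level $n$ is admissible, so $X^{n+1}$ exists and is unique. Lemma 4 and (24) require only admissibility of level $n$.

Lemma 4 and (21) give $\mathcal D_n\lesssim\epsilon^2$, hence $f_n\lesssim\rho$. Then (24) and (25) give $Y_n\lesssim\Lambda^3\rho$. With (27),
$$\|X^{n+1}-Z^{n+1}\|_{1,\infty}\le C\Lambda^3\rho\le Cc_0^{1/2}\rho^{1/2}.$$
So level $n+1$ is admissible if $c_0$ is small.

Now (16) gives $\Theta_{n+1}\lesssim\Theta_n+Y_n$. With (25),
$$\sum_{m\le n+1}\Theta_m^2+\sum_{m\le n}Y_m^2\le C\Lambda^6\rho^2\le Cc_0\rho\le\rho.$$
The required smallness of $c_0$ does not depend on $n$. This proves (H$_{n+1}$).

### Step 5. Conclusion

Estimates (21) and (27) thus hold up to time $T$. Assertion 1 follows from admissibility and (27). The $L^2$ bounds of assertion 2 follow from (21) and (6). Assertion 3 follows from $\sum_m\tau S_m^2\lesssim\epsilon^2$, the definitions of $\sigma$ and $y$, and interpolation estimates.

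Finally, (3) gives $\|u^m\|_\infty\lesssim h+\ell^{1/2}\|d^m\|_{1,2}\lesssim\ell^{1/2}\epsilon$. The nearest-point projection $\Sigma^m\to\Gamma(t_m)$ has degree one by admissibility, so it is onto. Hence $\|u^m\|_\infty$ bounds the Hausdorff distance. ∎

## References

1. J. W. Barrett, H. Garcke, R. Nürnberg, *Stable phase field approximations of anisotropic solidification*, arXiv:1210.6791.
2. J. W. Barrett, H. Garcke, R. Nürnberg, *On the parametric finite element approximation of evolving hypersurfaces in $\mathbb R^3$*, J. Comput. Phys. 227 (2008).
3. J. W. Barrett, H. Garcke, R. Nürnberg, *A variational formulation of anisotropic geometric evolution equations in higher dimensions*, Numer. Math. 109 (2008).
4. G. Dziuk, *An algorithm for evolutionary surfaces*, Numer. Math. 58 (1990), 603–611.
5. B. Li, *Convergence of Dziuk's semidiscrete finite element method for mean curvature flow of closed surfaces with high-order finite elements*, SIAM J. Numer. Anal. 59 (2021); erratum by G. Bai and B. Li.
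6. G. Bai, B. Li, *A new approach to the analysis of parametric finite element approximations to mean curvature flow*, Found. Comput. Math. 24 (2024).
7. Y. Li, *Convergence of the original BGN method for mean curvature flow*, arXiv:2609.25402.
8. Q. Rao, *Tangential stability and fully discrete convergence of the classical BGN scheme for curve shortening flow*, arXiv:2609.21868.
9. Y. Li, *Convergence of isoparametric BGN methods for mean curvature flow of closed surfaces with high-order finite elements*, arXiv:2610.08972.
10. J. Hu, B. Li, *Evolving finite element methods with an artificial tangential velocity for mean curvature flow and Willmore flow*, Numer. Math. 152 (2022).
11. B. Kovács, B. Li, C. Lubich, *A convergent evolving finite element algorithm for mean curvature flow of closed surfaces*, Numer. Math. 143 (2019), 797–853; and *A convergent evolving finite element algorithm for Willmore flow of closed surfaces*, Numer. Math. 149 (2021).
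12. B. Li, R. Tang, *Dynamic Ritz projection of mean curvature flow and optimal $L^2$ convergence of parametric FEM*, arXiv:2609.23361.
13. J. Fischer, S. Hensel, T. Laux, T. Simon, *The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions*, arXiv:2003.05478.
14. G. Dolzmann, *Optimal convergence for the finite element method in Campanato spaces*, Math. Comp. 68 (1999), 1397–1427.
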